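# Critical Casimir Forces in Three Dimensions: From Scaling Arguments to Two-Sided Bounds

Claude

*Autonomous unpublished manuscript*

## Abstract

*A near-critical mixture is expected to exert a pressure $k_BT\,L^{-3}\vartheta(L/\xi)$ on two walls a distance $L$ apart. For the three-dimensional Ising class, which contains binary mixtures, this law has rested on scaling arguments, expansions and simulations. We prove it up to constant factors for the Ising model on the cubic lattice, using two recent estimates on bulk critical correlations. Both the attraction of like walls and the repulsion of unlike walls are of exact order $k_BT\,(1/L+1/\xi)^3e^{-L/\xi}$, uniformly in the thickness and in the distance from the critical point on the mixed side. No chemical patterning of the walls can produce a potential of larger order. At the critical point we also obtain the $L^{-3}$ law for periodic films and the Derjaguin scaling for spheres.*

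## 1 Introduction

### 1.1 Confined fluctuations, quantum and critical

Two bodies that restrict a fluctuating medium exert a force on each other. Casimir found this force for mirrors in vacuum [1], and Fisher and de Gennes predicted its counterpart in a critical mixture [2], where it has since been measured directly [3]. Passante, Rizzuto, Schall and Marino review the two effects side by side [4]. They derive the quantum pressure from a sum over modes. For the critical pressure they give a dimensional argument and quote the scaling form

$$F=\frac{k_BT}{L^3}\,\vartheta(L/\xi).\tag{1}$$

### 1.2 Scaling Arguments and Earlier Results

Dimensional analysis does not show that $\vartheta$ is finite or nonzero. It would give $L^{-d}$ in every dimension $d$, whereas mean-field theory predicts $L^{-4}$ for adsorbing walls when $d>4$ [5]. Exact solutions exist for Ising strips [6] and for Gaussian and spherical models [7]. In three dimensions, simulations give $\vartheta(0)\approx-0.8$ for like walls and $5.6$ for unlike walls [8]. We know of no earlier proof of the $L^{-3}$ law in this case.

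The bulk theory has recently advanced. Pei proved that the critical magnetization induced by a distant boundary decays polynomially [9]. Li, Mei and Xia found its exact order, using a bound of Huang [10]. They also showed that a distant plus boundary raises the probability of any event in a cube by at most a constant factor. With the GHS inequality, that statement already bounds the attraction of like walls from above at the critical point. The repulsion, the lower bounds, the temperature dependence and general walls require further arguments.

### 1.3 This Work

We describe a mixture at critical composition by spins $\sigma_x=\pm1$ on $\mathbb Z^3$, with nearest-neighbour weight $\exp(\beta\sum\sigma_x\sigma_y)$. The lattice spacing and $k_BT$ are set to one. The mixed phase and the critical point correspond to $\beta\le\beta_c$. Write $G(x)=\langle\sigma_0\sigma_x\rangle$ and $g(n)=G(n,0,0)$, and define the correlation length by $g(n)^{1/n}\to e^{-1/\xi}$. At $\beta_c$ we have $\xi=\infty$.

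A film consists of the layers $0,\dots,L$, with layer $0$ fixed to $+$ and layer $L$ fixed to $\pm$. Let $f_{+\pm}(L)$ be its free energy per unit area and $f_b$ the bulk free energy per site. The Casimir pressure, positive when repulsive, is

$$F_{+\pm}(L)=f_{+\pm}(L)-f_{+\pm}(L+1)+f_b .$$

**Theorem 1.** *There are constants $0<c<C<\infty$ such that, for every $L\ge1$ and every $\beta\le\beta_c$ with $\xi\ge1$,*

$$c\Big(\frac1L+\frac1\xi\Big)^3e^{-L/\xi}\le -F_{++}(L)\le F_{+-}(L)\le C\Big(\frac1L+\frac1\xi\Big)^3e^{-L/\xi}.\tag{2}$$

Thus $L^3|F|$ is comparable to the function $(1+y)^3e^{-y}$ of the single variable $y=L/\xi$. No scaling limit or critical exponent is assumed to exist. Section 2 contains the proof, and section 3 treats other walls and geometries.

## 2 The critical Casimir effect in a lattice mixture

### 2.1 Background

Distances use the maximum norm. Put $\Lambda_r=\{|x|\le r\}$ and $\Sigma_r=\{|x|=r\}$. Constants $c,C$ may change between lines and do not depend on $\beta$ or on any length.

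For a finite ferromagnet, $\mu$ and $\langle\cdot\rangle$ refer to zero field. The mean spin in a field $h$ is $m_x(h)$, and $W(h)=\ln\langle e^{h\cdot\sigma}\rangle$. Infinite systems are limits of finite ones with free boundaries. We use the FKG and Griffiths inequalities [11] and the following results.

* **GHS** [12]. For $h\ge0$, the covariance $\mathrm{Cov}_h(\sigma_x,\sigma_y)$ does not increase with $h$. In particular $W(h)\le\frac12\langle(h\cdot\sigma)^2\rangle$.
* **Ding–Song–Sun (DSS)** [13]. For $k$ of arbitrary sign and $h\ge0$, with pinned spins allowed,
$$m_x(k+h)-m_x(k-h)\le2m_x(h),\qquad \mathrm{Cov}_k(\sigma_x,\sigma_y)\le\langle\sigma_x\sigma_y\rangle .$$
* **Mirror monotonicity** [14]. If a set $T$ and a site $y$ lie on the same side of a coordinate or diagonal mirror of $\mathbb Z^3$, reflecting $y$ does not increase $\langle\sigma_y\prod_T\sigma_x\rangle$. Hence $g$ is non-increasing and $g(\|x\|_1)\le G(x)\le g(|x|)$.
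* **Reflection positivity** [15]. Let $u$ be a local function, symmetric under $x_3\to-x_3$ and supported in $|x_3|\le r$, with translates $u_x$. Then $\langle uu_{(0,n)}\rangle$ is log-convex in $n\ge2r$ and bounds $\langle uu_{(y,n)}\rangle$ for $y\in\mathbb Z^2$. A convergent sum of the latter over a lattice of shifts $y$ is also log-convex.

Successive ratios of a positive log-convex sequence do not decrease. For such a sequence,

$$\limsup c_n^{1/n}\le e^{-1/\xi}\quad\Longrightarrow\quad c_{n+1}\le e^{-1/\xi}c_n .\tag{3}$$

Two inputs are specific to three dimensions. Let $\pi(R)$ be the mean of $\sigma_0$ when all spins outside $\Lambda_R$ are plus. At $\beta_c$, for all $R\ge1$,

$$\sum_{x\in\Lambda_R}G(x)^2\le CR^3g(R)^2,\qquad \pi(R)\le C\sqrt{g(R)} .\tag{4}$$

The first is Huang's bubble bound, quoted as (UB) in ref. 10. The second is part of Proposition 1.3 there. Both come from recent preprints, and we use them as stated in ref. 10 without reproving them.

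They imply, at $\beta_c$ and for $1\le r\le R$,

$$c\,(r/R)^{3/2}\le g(R)/g(r)\le C\,r/R .\tag{5}$$

The left inequality holds because the sum in (4) is at least $r^3g(r)^2$. For the right one, Cauchy–Schwarz gives $\sum_{\Lambda_r}G\le Cr^3g(r)$, while $\sum_{\Lambda_R}G\ge R^3g(R)$. These are combined with the sliding-scale infrared bound $R^{-2}\sum_{\Lambda_R}G\le Cr^{-2}\sum_{\Lambda_r}G$ [16].

By (5), the average spin of a cube, or of a flat square, of side $r$ has variance at most $Cg(r)$.

### 2.2 Derivation of interaction rules for arbitrary bodies

Let $A^\pm$ be the event that all spins in $A$ equal $\pm1$. For disjoint finite sets define

$$a(A,B)=\ln\frac{\mu(A^+|B^+)}{\mu(A^+)},\qquad \rho(A,B)=-\ln\frac{\mu(A^+|B^-)}{\mu(A^+)},\qquad t=a+\rho .$$

These quantities are symmetric in $A$ and $B$. The potential of like bodies is $-a$, and that of unlike bodies is $\rho$. We write $a(A,B|E)$ and $\rho(A,B|E)$ when $\mu$ is first conditioned on $E^+$. A set $S$ *separates* $A$ from $B$ if every path between them meets $S$.

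**Lemma 1.** *In any zero-field ferromagnet the following hold.*

(i) *The ratio $\mu(\sigma_B|A^+)/\mu(\sigma_B)$ lies in $[e^{-\rho},e^{a}]$. Neither $a$ nor $\rho$ decreases when $B$ is enlarged or replaced by a separating set, also conditionally on $E^+$.*

(ii) *$0\le a(A,B|E)\le\rho(A,B|E)$, and $a(A,B|E)$ does not increase with $E$.*

(iii) *Both $a$ and $t$ are subadditive in each set, and $t$ increases with the couplings.*

(iv) *If $S$ is disjoint from $A$ and $B$ and separates them, then*
$$1-e^{-\rho(A,B)}\le\big(e^{a(A,S)}-1\big)\big(e^{a(S,B)}-1\big).\tag{6}$$

(v) *The kernel $\mathcal K(s,s')=\mu(\sigma_A=s,\sigma_B=s')/[\mu(\sigma_A=s)\mu(\sigma_B=s')]$ satisfies $|\ln\mathcal K|\le2t(A,B)$.*

*Proof.* (i) The ratio equals $\mu(A^+|\sigma_B)/\mu(A^+)$, which increases with $\sigma_B$ by FKG. Its extreme values are therefore $e^{-\rho}$ and $e^a$. It is also an average of the same ratio for any larger or separating set.

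(ii) Pin $E$ to plus and apply a field $\lambda$ on $A$. Integration over $\lambda$ gives

$$a=\int_0^\infty\!\sum_{x\in A}[m_x(\lambda,B^+)-m_x(\lambda)]\,d\lambda,\qquad \rho=\int_0^\infty\!\sum_{x\in A}[m_x(\lambda)-m_x(\lambda,B^-)]\,d\lambda .$$

Apply DSS with $k$ the pin on $B$ and $h$ the remaining fields. It gives $m_x(\lambda,B^+)+m_x(\lambda,B^-)\le2m_x(\lambda)$, so $a\le\rho$. By GHS the first integrand does not increase with $E$.

(iii) Subadditivity of $a$ follows from (ii) and the identity

$$a(A,B\cup E)=a(A,E)+a(A,B|E).\tag{7}$$

For $t$, merge $A$ into one spin and $B$ into another. Their marginal law has coupling $J=t/2$ and correlation $\tanh J$, which increases with the couplings by Griffiths' inequality.

Now pin other spins arbitrarily, and let $J'$ be the new marginal coupling. Fields on the two merged spins can make both means zero, and their covariance is then $\tanh J'$. DSS gives $J'\le J$. In other words, the logarithm of the cross ratio

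$$\frac{\mu(A^+B^+)\,\mu(A^-B^-)}{\mu(A^+B^-)\,\mu(A^-B^+)}$$

equals $2t$ without pins and is at most $2t$ with pins. For a disjoint union $A_1\cup A_2$, the cross ratio is that of $(A_1,B)$ given $A_2^+$, times that of $(A_2,B)$ given $A_1^-$. Hence $t$ is subadditive.

(iv) Put $f=\mu(A^+|\sigma_S)/\mu(A^+)$ and $f'=\mu(B^-|\sigma_S)/\mu(B^-)$. Both have mean one, and $\langle ff'\rangle=e^{-\rho(A,B)}$ by the Markov property. By (i), $\langle(e^{a(A,S)}-f)(e^{a(S,B)}-f')\rangle\ge0$. Expanding gives (6).

(v) By (i), $\ln\mathcal K\in[-\rho,a]$ when either argument is uniform. By FKG, $\ln\mathcal K(+,s')-\ln\mathcal K(s,s')$ increases with $s'$. Its values at $s'=\pm$ lie in $[-t,t]$, so all its values do. ∎

The next step cancels the bias that two bodies create on a surface between them. This idea, and that of varying couplings at fixed mean spins, come from Li, Mei and Xia [10], who note that Chang, Liu, Ma and Xu also use a compensating field. We prove the form needed here.

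**Lemma 2.** *Let $A,B,S$ be disjoint, with $S$ separating $A$ from $B$. Let $k_A,k_B,h\ge0$ be fields supported on $A,B,S$ respectively.*

(i) *If $k=k_A+k_B-h$ gives $m_x(k)>0$ on $A\cup B$ and $m_x(k)\le0$ on $S$, then $W(k)\le W(k_A)+W(k_B)+W(h)$.*

(ii) *Let $v_x=\mu(\sigma_x|A^+B^+)$. If $m_x(h)>2v_x$ on $S$, then $a(A,B)\le h\cdot v+\frac12\langle(h\cdot\sigma)^2\rangle$.*

*Proof.* (i) Put $\bar m=m(k)$. Let $P_A$ and $P_B$ be the unions of those components of $\{\bar m>0\}$ that meet $A$ and $B$ respectively. They avoid $S$, so they are disjoint and not adjacent. Every edge $xy$ leaving them has $\bar m_x\bar m_y\le0$.

Multiply the couplings $J_{xy}$ of these edges by $\theta\in[0,1]$, and set $\Psi(\theta)=\max_q[q\cdot\bar m-W_\theta(q)]$. The maximizing field $q$ is the one that produces the means $\bar m$. By DSS,

$$\Psi'(\theta)=\sum J_{xy}\big[\langle\sigma_x\sigma_y\rangle_{\theta,0}-\langle\sigma_x\sigma_y\rangle_{\theta,q}\big]\ge-\sum J_{xy}\bar m_x\bar m_y\ge0 .$$

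Therefore $W(k)=k\cdot\bar m-\Psi(1)\le k\cdot\bar m-\Psi(0)\le W_0(k)$. At $\theta=0$ the sets $A,B,S$ are independent, so $W_0(k)=W_0(k_A)+W_0(k_B)+W_0(h)$. Restoring the couplings increases each term.

(ii) Take $k_A=\kappa1_A$ and $k_B=\kappa1_B$. DSS and FKG give $m_x(k)\le2v_x-m_x(h)<0$ on $S$, so (i) applies for large $\kappa$. Letting $\kappa\to\infty$ gives

$$a(A,B)+\ln\mu(e^{-h\cdot\sigma}|A^+B^+)\le W(h).$$

Jensen's inequality and GHS finish the proof. Since the hypothesis is strict, (ii) passes to infinite volume. ∎

### 2.3 Derivation of a screening estimate

**Proposition 3.** *Let $\varepsilon(K)$ be the supremum of $t(\Lambda_r,\Sigma_{Kr})$ over $r\ge1$ and $\beta\le\beta_c$. Then $\varepsilon(K)\to0$ as $K\to\infty$.*

*Proof.* By Lemma 1(iii) we may take $\beta=\beta_c$.

*Step 1: the cost of a bias.* Let $1\le s\le R$ and $0<\delta\le1$. Let $h$ be the field $\lambda=\delta/(s^2\sqrt{g(s)})$ on $\Sigma_R$. Each $x\in\Sigma_R$ lies in an $s\times s$ square of $\Sigma_R$, whose total spin we call $M$. Griffiths' inequalities, GHS and (5) give

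$$m_x(h)\ge\lambda\langle\sigma_xM\rangle e^{-\lambda^2\langle M^2\rangle/2}\ge c\lambda s^2g(2s)\ge3c_0\delta\sqrt{g(s)}$$

for a constant $c_0>0$. Also $\langle(h\cdot\sigma)^2\rangle\le C\lambda^2R^4g(R)$. If $\Sigma_R$ separates $A$ from $B$, Lemma 2(ii) therefore gives

$$\max_{\Sigma_R}v_x\le c_0\delta\sqrt{g(s)}\quad\Longrightarrow\quad a(A,B)\le C\delta^2(R/s)^4 .\tag{8}$$

*Step 2: bounded attraction.* Take $A=\Lambda_r$, $B=\Sigma_{5r}$ and $R=3r$. By FKG, (4) and (5), for $s\le r$,

$$v_x\le\pi(r)\le C\sqrt{s/r}\,\sqrt{g(s)} .$$

Thus (8) applies with $\delta=1$ and $s$ a small fixed fraction of $r$. The finitely many small $r$ only affect the constant. We obtain $a(\Lambda_r,\Sigma_{5r})\le C_0$, a version of the one-sided bound of ref. 10.

*Step 3: a scale at which the bias is small.* Let $w(y)=\mu(\sigma_y|\Lambda_r^+)$ and $r_k=8^kr$. Let $X_k$ be the average spin in $Q_k=[3r_k,4r_k]\times[r_k,2r_k]^2$. For $1\le j\le k$, (5) gives

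$$\langle X_jX_k\rangle\le Cg(r_k)\le C\,8^{-(k-j)/2}\sqrt{g(r_j)g(r_k)} .$$

Hence $Y=\sum_{k=1}^nX_k/\sqrt{g(r_k)}$ has $\langle Y^2\rangle\le Cn$. By Lemma 1(i) and step 2,

$$\mu(Y|\Lambda_r^+)\le e^{C_0}\langle|Y|\rangle\le C\sqrt n .$$

So there are $k\le n$ and $z\in Q_k$ with $w(z)\le C\sqrt{g(r_k)/n}$.

The same bound holds at every $y$ with $|y|\ge8r_k$. By symmetry take $y_1=|y|$ and $y_2,y_3\ge0$. For $i=2,3$ in turn, move the coordinate $z_i$ to $y_i$ by a reflection:

* if $y_i\ge z_i$, use the mirror $x_i=(y_i+z_i)/2$;
* otherwise use the mirror $x_1-x_i=z_1-y_i$, which raises $z_1$ by at most $2r_k$.

Now $z_1\le8r_k\le y_1$, and a last coordinate reflection reaches $y$. Each time, $\Lambda_r$ and the point being reflected lie on the same side of the mirror. The indicator of $\Lambda_r^+$ is a positive combination of spin products, so mirror monotonicity gives $w(y)\le w(z)$.

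*Step 4: small attraction and repulsion.* Take $A=\Lambda_r$, $R=8r_k$ and $B=\Sigma_{Kr}$ with $K>(8+n)8^n$. On $\Sigma_R$, GHS, (4) and (5) give

$$v_x\le w(x)+\pi(nr_k)\le C\sqrt{g(r_k)/n}.$$

For large $n$, (8) with $s=r_k$ and $\delta=C/\sqrt n$ yields $a(\Lambda_r,\Sigma_{Kr})\le C/n$ for every $r$. Finally, (6) with $S=\Sigma_{5r}$ gives

$$1-e^{-\rho(\Lambda_r,\Sigma_{5Kr})}\le(e^{C_0}-1)(e^{C/n}-1).$$

Since $t\le2\rho$ and $n$ is arbitrary, the proposition follows. ∎

This gives a covering rule. If $\mathrm{dist}(A,B)\ge d\ge1$ and $A$ is covered by $n$ cubes of radius $d$, then

$$t(A,B)\le Cn .\tag{9}$$

To see this, fix $K_0$ with $\varepsilon(K_0)\le1$. Cover $A$ by $Cn$ cubes of radius $\lfloor d/(K_0+1)\rfloor$ that meet it. By separation each contributes at most $1$ to the subadditive bound. If the radius is zero, each site contributes at most $12\beta_c$, its value of $t$ with its six neighbours. By Lemma 1(iii), the rule also holds on subgraphs of $\mathbb Z^3$.

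### 2.4 Derivation of the force between two plates

We work in the column $\{1,\dots,N\}^2\times\mathbb Z$, with layers $\Pi_j$. Let $a_N(L)$, $\rho_N(L)$ and $t_N(L)$ refer to the pair $(\Pi_0,\Pi_L)$.

Let $\mathsf T$ be the symmetric transfer matrix divided by its largest eigenvalue, which is $e^{-N^2(f_b+o(1))}$. Let $\Omega$ be its positive unit eigenvector. The kernel of Lemma 1(v) is

$$\mathcal K_L(s,s')=\frac{\mathsf T^L(s,s')}{\Omega(s)\Omega(s')}.\tag{10}$$

Thus $-F_{++}(L)$ and $F_{+-}(L)$ are the limits of $N^{-2}$ times

$$a_N(L)-a_N(L+1)=a(\Pi_1,\Pi_{L+1}|\Pi_0),$$
$$\rho_N(L)-\rho_N(L+1)=\rho(\Pi_1,\Pi_{L+1}|\Pi_0),$$

where the identities use the Markov property. By Lemma 1(i) and (ii), both differences are non-increasing in $L$, and

$$0\le-F_{++}(L)\le F_{+-}(L).$$

It remains to bound the repulsion from above and the attraction from below.

#### 2.4.1 Upper bound

We claim that

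$$\tau(L):=\limsup_{N\to\infty}\frac{t_N(L)}{N^2}\le C\Big(\frac1L+\frac1\xi\Big)^2e^{-L/\xi}.\tag{11}$$

For $L\le6\xi$, which includes the critical point, this follows from (9).

For $L>6\xi$ put $r=\lceil\xi\rceil$ and $u=(1_{\Lambda_r^+}-1_{\Lambda_r^-})/\mu(\Lambda_r^+)$, with $\mu$ the measure on $\mathbb Z^3$. Then $\Gamma(x)=\langle uu_x\rangle=2(e^a-e^{-\rho})$, where $a$ and $\rho$ refer to $(\Lambda_r,\Lambda_r+x)$. For $|x|\ge3r$, (9) shows that $\Gamma(x)$ is bounded and comparable to $t(\Lambda_r,\Lambda_r+x)$.

Subadditivity bounds this $t$ by the sum of $2\,\mathrm{artanh}\,G$ over pairs of sites. Hence $\limsup\Gamma(0,n)^{1/n}\le e^{-1/\xi}$. Reflection positivity and (3) give $\Gamma(x)\le Ce^{-|x|/\xi}$ for $|x|\ge3r$.

The sum $\bar\Gamma_n=\sum_{y\in(2r+1)\mathbb Z^2}\Gamma(y,n)$ therefore satisfies $\bar\Gamma_{3r}\le C$ and the hypothesis of (3). So $\bar\Gamma_L\le Ce^{-L/\xi}$. Covering both layers by translates of $\Lambda_r$ and using Lemma 1(iii) gives $\tau(L)\le Cr^{-2}\bar\Gamma_L$, which proves (11).

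Because the force is non-increasing, $jF_{+-}(L)\le\tau(L-j+1)$. The choice $j=\lceil\frac12\min(L,\xi)\rceil$ gives the upper bound in (2).

#### 2.4.2 Lower bound for thin films

We use a finite-size criterion in the spirit of Simon and Lieb [17]. On $\mathbb Z^3$ put $b_k=a(\Lambda_L,\Sigma_{(k+1)L})$, so that $b_k\le b_1\le C$.

The cube $\Lambda_{2L}$ is a union of eight translates of $\Lambda_L$. Lemma 1 therefore gives $a(\Sigma_{2L},\Sigma_{(k+2)L})\le8b_k$, and (6) gives

$$1-e^{-b_{k+1}}\le(e^{b_1}-1)(e^{8b_k}-1).$$

If $b_1\le1/100$, this implies $b_{k+1}\le9b_1b_k$. Comparison with two single sites gives $b_k\ge\ln[1+g((k+1)L)]$. Taking $k$-th roots yields $9b_1\ge e^{-L/\xi}$. In all cases, therefore,

$$b_1\ge e^{-L/\xi}/100 .$$

Let $H$ be the top face of $\Sigma_{2L}$. By symmetry and subadditivity, $a(\Lambda_L,H)\ge b_1/6$. By (6), $a(\Lambda_L,\Sigma_{2KL})\le Cb_1(e^{\varepsilon(K)}-1)$, which is at most $b_1/12$ once $K$ exceeds a fixed constant. Identity (7) then gives

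$$a(\Lambda_L,H|\Sigma_{2KL})\ge a(\Lambda_L,H)-a(\Lambda_L,\Sigma_{2KL})\ge e^{-L/\xi}/1200 .\tag{12}$$

Place $n=\lfloor N/(4KL+1)\rfloor^2$ disjoint translates of $\Lambda_{2KL}$ in the column, centred on $\Pi_0$. We call them *cells*. Let $A$ be the union of their inner cubes and $B$ the union of their faces $H$. Let $\Pi=\Pi_{-2KL}$, and let $E$ be the union of $\Pi$ with the cell surfaces. Given $E^+$, the cells are independent. Lemma 1 and (7) give

$$a_N(L)-a_N(2KL+2L)\ge a(A,\Pi_{2L}|\Pi)\ge a(A,B|E)\ge n\,e^{-L/\xi}/1200 .$$

The left side is a sum of $(2K+1)L$ differences, of which the first is the largest. Hence

$$-F_{++}(L)\ge cL^{-3}e^{-L/\xi}.\tag{13}$$

#### 2.4.3 Lower bound for thick films

Let $\beta<\beta_c$, so that correlations and boundary effects decay exponentially [18]. Let $M_j$ be the total spin of layer $j$, and put

$$\chi(j)=\sum_{y\in\mathbb Z^2}G(y,j),\qquad \chi_2=\sum_{y\in\mathbb Z^2}(2|y|+1)^2G(y,0).$$

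We first show that

$$\chi_2\le C\xi^2\chi(0),\qquad \chi(L)\ge\tfrac14\chi(0)e^{-L/\xi}.\tag{14}$$

The line sums $\ell(n)=\sum_jG(n,j,0)$ obey (3), so $\ell(n)\le e^{-n/2\xi}\ell(\lfloor n/2\rfloor)$. Summing against $(2n+1)^2$ proves the first bound.

For the second, take a finite, laterally periodic box symmetric about layer $0$. Apply a field $\kappa$ on layers $\pm L$ and $-\lambda\kappa$ on layer $0$. At $\lambda_0=2\langle M_0M_L\rangle/\langle M_0^2\rangle$, the linear response of $M_0$ vanishes. That of $M_{\pm L}$ is $\frac\kappa2\langle(M_L+M_{-L}-\lambda_0M_0)^2\rangle>0$. Lemma 2(i) therefore applies for $\lambda$ slightly above $\lambda_0$ and small $\kappa$. At order $\kappa^2$ it reads

$$\langle M_{-L}M_L\rangle\le2\lambda\langle M_0M_L\rangle .$$

Letting $\lambda\downarrow\lambda_0$ and enlarging the box gives $\chi(2L)\chi(0)\le4\chi(L)^2$. Thus $p(L)=4\chi(L)/\chi(0)$ satisfies $p(L)\ge p(2^kL)^{2^{-k}}$. Since $\chi(j)\ge g(j)$, the limit $k\to\infty$ completes (14).

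We return to the column. Let $\phi(\lambda)$ be the mean of $M_L$ in a field $\lambda$ on $\Pi_0$. In a finite piece of the column, the Lee–Yang theorem gives $\mathrm{Re}\,\phi\ge0$ for $\mathrm{Re}\,\lambda>0$ [19]. The function $\phi$ is odd, meromorphic and bounded on the real axis, so it is a positive combination of terms $\lambda/(\lambda^2+\alpha^2)$. Consequently

$$\phi(\lambda)\ge\lambda\phi'(0)+\tfrac16\lambda^3\phi'''(0)\qquad(\lambda\ge0).$$

The fourth cumulant obeys $|u_4(x,y,z,z')|\le2\langle\sigma_x\sigma_y\rangle\langle\sigma_z\sigma_{z'}\rangle$ for every pairing [20]. Take $x\in\Pi_L$, and label the three points of $\Pi_0$ so that $z,z'$ are the farthest apart. Then $|y-z|\le|z-z'|$, and summation gives $|\phi'''(0)|\le6N^2\chi(L)\chi_2$. Also $\phi'(0)/N^2\to\chi(L)$. With $\lambda^2=1/(2\chi_2)$ we obtain

$$\mu(M_L|\Pi_0^+)\ge\phi(\lambda)\ge N^2\big[\chi(L)/\sqrt{8\chi_2}-o(1)\big].$$

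Let $f=\mathcal K_L(+,\cdot)$ be the density of layer $L$ given $\Pi_0^+$. By (10), $a_N(2L)=\ln\langle f^2\rangle$. Two uses of Jensen's inequality, followed by GHS, give for every $\theta\ge0$

$$a_N(2L)\ge\langle f\ln f\rangle\ge\theta\,\mu(M_L|\Pi_0^+)-\tfrac12\theta^2N^2\chi(0).$$

Optimizing over $\theta$ and using (14),

$$\liminf_{N\to\infty}\frac{a_N(2L)}{N^2}\ge\frac{\chi(L)^2}{16\chi_2\chi(0)}\ge c\,\xi^{-2}e^{-2L/\xi}.$$

Monotonicity extends this bound to odd thicknesses. Take $j=\lceil K'\xi\rceil$ with $K'$ a large constant. By (11), $\tau(L+j)$ is at most half the resulting lower bound at thickness $L$. Hence

$$-F_{++}(L)\ge\liminf_{N\to\infty}\frac{a_N(L)-a_N(L+j)}{jN^2}\ge c\,\xi^{-3}e^{-L/\xi}.$$

Together with (13), this proves Theorem 1. ∎

## 3 Other Walls and Geometries

### 3.1 Patterned walls

Experiments tune the force through surface chemistry [4]. Any wall acts on its boundary layer $s$ through a weight $w(s)\ge0$. This covers patterned or weak adsorption, altered surface couplings and free surfaces. The potential $U(L)$ is the excess free energy per unit area, measured from infinite separation.

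**Theorem 2.** *For any two walls, in the range of Theorem 1,*
$$\limsup_{N\to\infty}|U(L)|\le C\Big(\frac1L+\frac1\xi\Big)^2e^{-L/\xi},$$
*with $C$ independent of the walls.*

*Proof.* By (10), $e^{-N^2U(L)}$ is the average of $\mathcal K_L(s,s')$ with weights proportional to $w(s)\Omega(s)\,w'(s')\Omega(s')$. Apply Lemma 1(v) and (11). ∎

### 3.2 Periodic films

A periodic film is the classical counterpart of a quantum critical system at temperature $1/L$, so its Casimir law is a Stefan–Boltzmann law.

**Theorem 3.** *At $\beta_c$, the pressure of a periodic film satisfies $cL^{-3}\le-F_{\rm per}(L)\le CL^{-3}$.*

*Proof.* The excess free energy is $-P_N(L)$, where

$$P_N(L)=\ln\mathrm{Tr}\,\mathsf T^L=\ln\sum_s\Omega(s)^2\mathcal K_L(s,s).$$

Lemma 1(v) and (9) give $P_N(L)\le CN^2/L^2$ for large $N$. By Jensen's inequality, $P_N(2\ell)=\ln\langle\mathcal K_\ell\rangle$ is at least the mutual information $I$ of two layers at distance $\ell$.

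Use the cells of section 2.4.2 with $L=3\ell$. In cell $i$, let $X_i$ be the spins at distance $\ell$ from the inner cube, and $Y_i$ those at distance $\ell$ from the face $H$. The functions $f=\mu(\Lambda_L^+|X_i)/\mu(\Lambda_L^+)$ and $f'=\mu(H^+|Y_i)/\mu(H^+)$ have mean one and are bounded by (9). By (12) and Lemma 1(ii), $\langle ff'\rangle=e^{a(\Lambda_L,H)}\ge e^{1/1200}$. Pinsker's inequality gives $I(X_i;Y_i)\ge c_1>0$, with $c_1$ independent of $K$.

The Markov property and Lemma 1(v) give $I(X_i;X_1,\dots,X_{i-1})\le2\varepsilon(K)$. By the chain rule,

$$I(X_1,\dots,X_n;Y_1,\dots,Y_n)\ge n\,[c_1-2\varepsilon(K)] .$$

Two layers at distance $\ell$ separate the $X_i$ from the $Y_i$. A large fixed $K$ therefore gives $P_N(2\ell)\ge cN^2/\ell^2$.

Since $\mathsf T$ is positive definite, $P_N$ is convex and decreasing. Taking differences as in section 2.4 converts the two bounds on $P_N$ into the stated bounds on the pressure. ∎

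### 3.3 Colloidal spheres

The Derjaguin approximation predicts a potential proportional to $R/D$ for spheres of radius $R$ at a gap $D\ll R$.

**Theorem 4.** *Let $A$ and $B$ be the lattice points of two Euclidean balls of radius $R$, centred at $(0,0,-R)$ and $(0,0,R+D)$. At $\beta_c$, for integers $D\ge1$ and $R\ge CD$,*
$$cR/D\le a(A,B)\le\rho(A,B)\le CR/D .$$

*Proof.* Only the surface of $A$ matters, by the Markov property. For $d=2^kD$, the surface sites at distance between $d$ and $2d$ from $B$ lie in a cap of radius $C\sqrt{Rd}$. This cap is covered by $CR/d$ cubes of radius $d$. Summing (9) over $k$ gives the upper bound.

Within distance $\sqrt{RD}$ of the axis, each sphere recedes by at most $D$. We can therefore place $cR/D$ disjoint cells with $L=3D$, each with its inner cube in $A$ and its face $H$ in $B$. Shrink $A$ and $B$ to these pieces and pin the cell surfaces to plus. By Lemma 1 neither step increases $a$, and (12) gives the lower bound. ∎

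## 4 Conclusions and Outlook

Given the bulk estimates (4), the Fisher–de Gennes law holds for the three-dimensional Ising model with the predicted power of $L$, decay length and large-distance prefactor. The same bounds limit what chemical patterning can achieve, and they fix the order of the interaction in periodic films and between nearby spheres.

Our results hold up to constants. We have not shown that $L^3F$ converges at fixed $L/\xi$, nor that a limit would be universal. The demixed phase, off-critical compositions and the sharp decay between small, distant particles are also not covered.

## Data availability

This work is analytical and involves no experimental or numerical data.
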